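# Counting curves with good reduction outside a finite set of primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faltings proved that there are finitely many curves of genus $g\ge2$ over a number field $K$ with good reduction outside a finite set $S$. His proof gives no bound for their number. We prove the effective bound $N^{c\log N}$, where $N$ is essentially the discriminant of $K$ times the product of the norms of the primes in $S$, and $c$ depends only on $g$ and $[K:\mathbb Q]$. A zero-free half-plane for Dedekind zeta functions improves this to $N^{c\log\log N}$.

## 1. Introduction

Let $K$ be a number field of degree $d$ and absolute discriminant $D_K$. Let $S$ be a finite set of finite places of $K$, and put
$$N=16\,D_K\prod_{v\in S}\mathrm Nv .$$
The factor 16 only ensures that $\log\log N>1$. Curves are smooth, projective and geometrically connected. For $g\ge2$, let $\mathrm{Sh}_g(K,S)$ be the set of $K$-isomorphism classes of curves of genus $g$ over $K$ with good reduction outside $S$. Shafarevich conjectured in 1962 that this set is finite, and Faltings [Fa] proved it.

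### Previous results

Faltings's method bounds the number of isogeny classes of the Jacobians (see Deligne [De]). It does not bound $\#\mathrm{Sh}_g(K,S)$. The estimates of Raynaud, Masser–Wüstholz and Gaudron–Rémond bound the size of an isogeny class only in terms of the height of one of its members, and no bound for that height is known. Alpöge [Al, §1] discusses this gap.

Bounds were known for special classes.

* For hyperelliptic curves, von Känel [vK1] gave an explicit bound. He also indicated how to obtain one that is polynomial in $\prod \mathrm Nv$ for fixed $K$.
* For cyclic covers of $\mathbb P^1$ of prime degree, de Jong and Rémond [dJR] bounded the height.
* For abelian varieties of $\mathrm{GL}_2$-type, von Känel [vK2] gave a polynomial bound over $\mathbb Q$, and Alpöge [Al] gave an effective bound over any number field.

Alpöge and Lawrence [AL] gave a general algorithm whose termination depends on the Hodge, Tate and Fontaine–Mazur conjectures. Over complex function fields, Heier [He] gave an effective bound. To my knowledge, no upper bound for $\#\mathrm{Sh}_g(K,S)$ was known for any $g\ge3$, even for $K=\mathbb Q$ and with ineffective constants depending on $g$.

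### New results

For $0<\delta\le\frac12$, let $\mathrm{QRH}(\delta)$ be the statement that no Dedekind zeta function vanishes in $\operatorname{Re}s>1-\delta$.

**Theorem A.** *Let $g\ge2$ and $d\ge1$.*

1. *There is an effectively computable $c=c(g,d)$ such that, for all $K$ of degree $d$ and all $S$,*
$$\#\mathrm{Sh}_g(K,S)\le N^{c\log N}.$$
2. *If $\mathrm{QRH}(\delta)$ holds, then $\#\mathrm{Sh}_g(K,S)\le N^{c\log\log N}$ with $c=c(g,d,\delta)$.*

Part 1 is unconditional. Cureton and Thorner [CT], building on preprints of OpenAI, have announced a proof of $\mathrm{QRH}(\delta)$ for an absolute $\delta>0$. With their theorem, part 2 is unconditional too. I have not checked that preprint, so I keep it as a hypothesis.

By part 2, the number of genus $g$ curves over $\mathbb Q$ whose bad primes have product at most $x$ is $x^{O(\log\log x)}$. Quadratic twists of one hyperelliptic curve show that it is $\gg x$. So only the factor $\log\log x$ in the exponent could be superfluous.

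Theorem A follows from a global result and a local one.

**Theorem B.** *For every $g\ge1$, both bounds of Theorem A hold for the number of $K$-isogeny classes of $g$-dimensional abelian varieties over $K$ with good reduction outside $S$.*

For comparison, listing the possible traces on a Faltings–Serre set of primes gives $\exp(N^c)$ in part 1 and $\exp((\log N)^c)$ in part 2.

Let $C$ be a curve of genus $g\geq 2$ over any base, with Jacobian $J$. Let $q\nmid 2g-2$ be a prime invertible on the base. Define $C^{(q)}\to C$ as the pullback of $[q]:J\to J$ along
$$C\to J,\qquad x\mapsto\mathcal O((2g-2)x)\otimes\omega_C^{-1}.$$
This is an étale $J[q]$-torsor whose formation commutes with base change. Its geometric fibres are connected, since geometrically the map $C\to J$ is a translate of $2g-2$ times an Abel–Jacobi map. They have genus $1+q^{2g}(g-1)$.

**Theorem C.** *Given $g\ge2$ and $d\ge1$, there are a finite set $Q$ of primes not dividing $2g-2$ and integers $p_0,b_0$ with the following property. Let $p>p_0$ be a prime that is a primitive root modulo every $q\in Q$. Let $[\mathbb F:\mathbb F_p]\le d$, and let $C_0/\mathbb F$ be a curve of genus $g$. Let $\Sigma$ be a set of lifts of $C_0$ to the Witt ring $W(\mathbb F)$. Suppose that for each $q\in Q$ the Jacobians of the $C^{(q)}$, $C\in\Sigma$, are all isogenous over $W(\mathbb F)[1/p]$. Then the generic fibres of the members of $\Sigma$ lie in at most $b_0$ geometric isomorphism classes.*

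These results give no bound for heights, and they do not count isomorphism classes of arbitrary abelian varieties. The constant in Theorem A comes from a terminating computation, and I have no closed formula for it.

### Method

The starting point is the key idea of Mayle and Wang [MW, §§4–5], which goes back to Faltings and Serre. Two $\ell$-adic representations with different traces are already distinguished on a finite quotient of bounded order. Effective Chebotarev then supplies a small prime that distinguishes them, and the Weil bound limits how congruent they can be. Mayle and Wang use this to bound nonsurjective primes. We use it to count isogeny classes.

To pass from isogeny classes to curves without using heights, we apply that count to the covers $C^{(q)}$. The proof of Theorem C uses three ideas from the literature:

* from Lawrence and Venkatesh [LV], that long Frobenius orbits constrain $p$-adic periods;
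* from Lawrence and Sawin [LS], twisting by torsion characters;
* from Urbanik [Ur], imposing constructible conditions on jets of period maps.

The usual obstacle to this method is that it requires large monodromy on every subvariety of the moduli space. We avoid monodromy by studying the singularities of the twisted period map as a function of the character (§3). For related work on recovering curves from isogeny classes of covers, see [SV] and [Pr].

## 2. Proof of Theorem B

In this section, $c$ denotes effective constants depending only on $g$, $d$, the integer $b$ below, and $\delta$ when $\mathrm{QRH}(\delta)$ is assumed. Let $G_S$ be the Galois group of the maximal extension of $K$ unramified at the finite places outside $S$.

**Lemma 2.1.** *An extension $L/K$ of degree at most $b$ that is unramified outside $S$ has $D_L\le N^c$. For a group $\Gamma$ of order at most $b$, there are at most $N^c$ continuous homomorphisms $G_S\to\Gamma$.*

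*Proof.* At a place $w$ of ramification index $e$, the exponent of the different is at most $e-1+w(e)$. This gives the first claim. By Schmidt [Sc], the number of fields of degree $r$ and absolute discriminant at most $D$ is $O_r(D^{(r+2)/4})$. So there are at most $N^c$ possible kernels, and each belongs to at most $b^b$ homomorphisms. ∎

**Lemma 2.2.** *Let $L/K$ be Galois of degree at most $b$ and unramified outside $S$. Every $\sigma\in\operatorname{Gal}(L/K)$ is a Frobenius element at some $v\notin S$ with $\mathrm Nv\le Y$. Here $Y=N^c$ unconditionally, and $Y=(\log N)^c$ under $\mathrm{QRH}(\delta)$.*

*Proof.* As in [MW], we avoid $S$ by adjoining a square root. Let $a$ be the product of the rational primes that equal 2 or lie below $S$. Let $L'$ be the Galois closure of $L(\sqrt a)$ over $\mathbb Q$. It has bounded degree, $D_{L'}\le N^c$, and every prime dividing $a$ ramifies in it.

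Lift $\sigma$ to $\sigma'\in\operatorname{Gal}(L'/K)$. It suffices to find a rational prime $p\le Y$, unramified in $L'$, and a prime $\mathfrak P\mid p$ with Frobenius $\sigma'$. The place of $K$ below $\mathfrak P$ then has norm $p$ and lies outside $S$. Lagarias, Montgomery and Odlyzko [LMO] prove that such a $p$ exists with $p\le 2D_{L'}^{c}$.

Under $\mathrm{QRH}(\delta)$ the argument is standard; see [FSW] for precise versions. Let $L_0$ be the fixed field of $\sigma'$. The Hecke $L$-functions of the cyclic extension $L'/L_0$ have product $\zeta_{L'}$, so they have no zeros in $\operatorname{Re}s>1-\delta$. On $\operatorname{Re}s=1-\delta/2$, their logarithmic derivatives are therefore $O(\log(N(|s|+2)))$. Integrate against $\Gamma(s)x^s$, shift to this line, and use orthogonality of characters. This gives
$$\sum_{\mathfrak p}(\log \mathrm N\mathfrak p)\,e^{-\mathrm N\mathfrak p/x}=\frac{x}{[L':L_0]}+O\big(x^{1-\delta/2}\log N\big).$$
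The sum is over the degree-one primes of $L_0$ that have Artin symbol $\sigma'$ and lie above rational primes unramified in $L'$. The omitted primes and prime powers contribute $O(x^{1/2}+\log x\log N)$, which is absorbed in the error. Terms with $\mathrm N\mathfrak p>x^2$ contribute $O(1)$. Now take $x=(c\log N)^{2/\delta}$. ∎

*Proof of Theorem B.* Multiplying $N$ by at most $2^d$, we may assume that $S$ contains the places above 2. Let $A,A'$ be non-isogenous abelian varieties of the kind being counted, with $2$-adic representations $\rho,\rho':G_S\to\mathrm{GL}_{2g}(\mathbb Z_2)$. By Faltings's semisimplicity and isogeny theorems, $\operatorname{tr}\rho\ne\operatorname{tr}\rho'$.

Let $R\subset M_{2g}(\mathbb Z_2)^2$ be the $\mathbb Z_2$-span of the image of $(\rho,\rho')$. It is an algebra of rank at most $8g^2$. The linear form $\tau(x,x')=\operatorname{tr}x-\operatorname{tr}x'$ maps $R$ onto $2^e\mathbb Z_2$ for some $e$. Hence $2^{-e}\tau\bmod2$ is a nonzero class function on the image of $G_S$ in $(R/2R)^\times$. This image has order at most $2^{8g^2}$. By Lemma 2.2 and the Weil bound, there is a place $v\notin S$ at which the Frobenius traces satisfy
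$$0<|a_v(A)-a_v(A')|\le4g\sqrt Y.$$
Let $j$ be minimal with $2^j>4g\sqrt Y$. We have shown that $\rho\bmod2^j$ determines the isogeny class of $A$.

It remains to count homomorphisms $G_S\to\mathrm{GL}_{2g}(\mathbb Z/2^j)$. There are at most $N^c$ choices for the reduction $\bar\rho$ modulo 2. Two lifts modulo $2^{i+1}$ of one homomorphism modulo $2^i$ differ by a factor $1+2^i\xi$, where $\xi$ is a cocycle with values in $\operatorname{ad}\bar\rho$. Such a cocycle is determined by the homomorphism
$$(1+\varepsilon\xi)\bar\rho:G_S\to\mathrm{GL}_{2g}(\mathbb F_2[\varepsilon]/\varepsilon^2).$$
By Lemma 2.1 there are at most $N^c$ choices at each step, with $c$ independent of $i$. The total is at most $N^{cj}$, and $j\le c\log Y$. ∎

## 3. Twisted periods along a complex arc

From now on, $g\ge2$ and $h=g-1$. In this section $(C_t)_{t\in\Delta}$ is a holomorphic family of compact Riemann surfaces of genus $g$ over a disc centred at 0. We identify their cohomology groups topologically. **We assume that $H^{1,0}(C_t)\subset H^1(C_0,\mathbb C)$ is not constant.**

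Let $J=\operatorname{Pic}^0(C_0)$, and let $X$ be the algebraic group of line bundles with connection on $C_0$. It is an extension of $J$ by a vector group. As a complex Lie group,
$$X=\operatorname{Hom}(H_1(C_0,\mathbb Z),\mathbb C^\times).$$
Algebraic notions on $X$ always refer to the structure coming from connections on $C_0$.

For $\chi\in X$, let $\mathbb L_\chi$ be the corresponding local system, and put $L_{\chi,t}=\mathbb L_\chi\otimes\mathcal O_{C_t}$. The set
$$V_t=\{\chi\in X: L_{\chi,t}\text{ is trivial}\}$$
is a closed Lie subgroup isomorphic to $\mathbb C^g$, with Lie algebra $H^{1,0}(C_t)$. In particular, it is torsion-free. The kernel of $X\to J$ is $V_0$, and $X[q]\cong J[q]$ for every prime $q$. A *similitude* of $X[q]$ is an automorphism that multiplies the Weil pairing by a scalar $\mu\in\mathbb F_q^\times$, called its *multiplier*.

For $\chi\ne1$, the space $H_\chi=H^1(C_0,\mathbb L_\chi)$ has dimension $2h$. De Rham cohomology on $C_0$ makes these spaces into an algebraic vector bundle $\mathcal H$ on $X\setminus\{1\}$. For $\chi\notin V_t$ there is an exact sequence
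$$0\to H^0(C_t,\Omega^1\otimes L_{\chi,t})\to H_\chi\to H^1(C_t,L_{\chi,t})\to0. \tag{1}$$
Write $F_\chi(t)\subset H_\chi$ for the first term. It has dimension $h$ and depends holomorphically on $(\chi,t)$.

**Proposition 3.1.** *For every $k\ge1$ there is an $s_0$, depending on the family, with the following property. Let $q$ be a prime, and let $\phi$ be a similitude of $X[q]$ whose multiplier has order greater than $s_0$. Then some $\phi$-orbit contains nontrivial characters $\chi_1,\dots,\chi_k$ for which the lines*
$$\bigotimes_{i=1}^k\det F_{\chi_i}(t)\ \subset\ \bigotimes_{i=1}^k\wedge^hH_{\chi_i}\qquad(t\in\Delta) \tag{2}$$
*span a space of dimension at least $2^k$.*

The proof takes four lemmas.

**Lemma 3.2.** *Fix $t$. The subbundle $\chi\mapsto F_\chi(t)$ on $X\setminus V_t$ does not extend to a holomorphic subbundle of $\mathcal H$ near any $\chi_0\in V_t\setminus\{1\}$.*

*Proof.* We have $h^0(L_{\chi_0,t})=1$ and $h^1(L_{\chi_0,t})=g$. Near $\chi_0$, the cohomology of the family $L_{\chi,t}$ is therefore computed, compatibly with base change, by a complex $\mathcal O\xrightarrow{y}\mathcal O^g$. The common zero set of the entries of $y$ is $V_t$, which has codimension $g\ge2$. So these entries have no common factor in any local ring, and $\mathcal R=\operatorname{coker}y$ is torsion-free. By (1), the natural map $\mathcal H\to\mathcal R$ is surjective off $V_t$, with kernel the given subbundle.

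Suppose the subbundle extends, with locally free quotient $\mathcal Q$ of rank $g-1$. Since $\mathcal R$ is torsion-free, we get a map $\mathcal Q\to\mathcal R$, which is an isomorphism off $V_t$. By Hartogs's theorem, the composite $\mathcal O^g\to\mathcal R\to\mathcal Q$ defined off $V_t$ extends across $V_t$. The extension kills $y$, so it induces a map $\mathcal R\to\mathcal Q$.

The composite $\mathcal R\to\mathcal Q\to\mathcal R$ is the identity off $V_t$, hence everywhere. Thus $\mathcal R$ is locally generated by $g-1$ sections. But its fibre at $\chi_0$ has dimension $g$. ∎

Choose a nonempty affine Zariski open $U\subset X\setminus V_0$ on which $\mathcal H$ has an algebraic basis $e_1,\dots,e_{2h}$ with $e_1,\dots,e_h$ spanning $F_\chi(0)$. Near $U\times\{0\}$, the space $F_\chi(t)$ is spanned by vectors
$$e_a+\sum_{b=1}^hf_{ab}(\chi,t)\,e_{h+b}\qquad(1\le a\le h),$$
with $f_{ab}$ holomorphic. Their Taylor coefficients in $t$ are algebraic:
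$$f_{ab}\in\mathcal O(U)[[t]], \tag{3}$$
where $\mathcal O(U)$ is the ring of regular functions.

To see this, let $R=\mathbb C[t]/(t^{r})$, and let $C_R$ be the induced infinitesimal deformation of $C_0$, which is algebraic. We use the crystalline nature of connections and their de Rham cohomology [BO1, §§6–7], here in characteristic zero. The universal connection on $C_0\times U$ extends canonically to $C_R\times U$, and its first de Rham cohomology is algebraically identified with $\mathcal H|_U\otimes R$. At each $\chi$ this is the topological identification, because the analytic de Rham complexes of $C_R$ and of the trivial deformation both resolve $\mathbb L_\chi\otimes R$. The Hodge subbundle for $C_R\times U$ is algebraic, and (3) follows.

Let $\mathbb C\{t\}$ be the ring of convergent series. Let $\mathcal A=\mathcal O(U)\otimes_{\mathbb C}\mathbb C\{t\}$ be the algebraic tensor product, viewed as a subring of the domain $\mathcal O(U)[[t]]$.

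**Lemma 3.3.** *Some $f_{ab}$ does not lie in the fraction field of $\mathcal A$.*

*Proof.* Suppose that $Bf_{ab}=A_{ab}$ for all $a,b$, with $A_{ab},B\in\mathcal A$ and $B\ne0$. Fix a sufficiently small $t\ne0$. Then $B(\cdot,t)\neq0$, and the functions $A_{ab}(\cdot,t)/B(\cdot,t)$ define a rational section $s_t$ of the Grassmann bundle of $\mathcal H$. It agrees with $\chi\mapsto F_\chi(t)$ on a nonempty analytic open set. By analytic continuation, the two agree wherever both are defined.

A rational map on a smooth variety is regular wherever it extends holomorphically. So $s_t$ is regular off $V_t$. By Lemma 3.2 it is regular at no point of $V_t\setminus\{1\}$. Hence $V_t\setminus\{1\}$ is its indeterminacy locus, and $V_t$ is Zariski closed in $X$.

Thus $V_t$ is a connected commutative algebraic group without torsion, so it is a vector group. Its image in $J$ is therefore trivial, and $V_t\subset V_0$. Comparing Lie algebras gives $H^{1,0}(C_t)=H^{1,0}(C_0)$ for all small $t$. This contradicts our assumption. ∎

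**Lemma 3.4.** *For each $k$ there is a proper Zariski closed set $Z\subset X^k$, containing $X^k\setminus U^k$, such that for $(\chi_1,\dots,\chi_k)\notin Z$ the lines (2), with $t$ near 0, span a space of dimension at least $2^k$.*

*Proof.* Let $f=f_{ab}$ be given by Lemma 3.3. Both 1 and $\pm f(\chi,t)$ occur among the Plücker coordinates of $F_\chi(t)$. So the coordinates of a generator of (2) include, up to sign, the $2^k$ series
$$\prod_{i\in I}f(\chi_i,t),\qquad I\subset\{1,\dots,k\}. \tag{4}$$
It suffices that these be linearly independent over $\mathbb C$. By (3), this is a Zariski open condition on $U^k$. We find one tuple satisfying it by induction on $k$, starting with the empty tuple.

Let $u_1,\dots,u_r\in\mathbb C\{t\}$ be the independent series (4) for $\chi_1,\dots,\chi_{k-1}$. The $2r$ series $u_j$ and $fu_j$ are linearly independent over $\mathcal O(U)$, because $f\notin\operatorname{Frac}\mathcal A$. Some $2r\times2r$ minor of their matrix of Taylor coefficients is therefore a nonzero element of $\mathcal O(U)$. Choose $\chi_k$ where it does not vanish. ∎

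The unitary characters form a compact torus $X^u\subset X$. We let homomorphisms $J^k\to J$ act on $X^k$ through the projection $X^k\to J^k$.

**Lemma 3.5.** *There are finitely many nonzero homomorphisms of abelian varieties $\alpha_1,\dots,\alpha_s:J^k\to J$ such that every closed subgroup of $(X^u)^k$ contained in $Z$ is killed by one of them.*

*Proof.* First, a proper algebraic subgroup $G\subset X^k$ cannot surject onto $J^k$. If it did, the kernel would be a vector group, hence divisible. Every torsion point of $J^k$ would then lift to a torsion point of $G$. So $G$ would contain all the torsion of $X^k$, and hence $(X^u)^k$. But $(X^u)^k$ lies in no proper analytic subset of $X^k\cong(\mathbb C^\times)^{2gk}$.

By Poincaré reducibility, every proper algebraic subgroup of $X^k$ is therefore killed by a nonzero homomorphism $J^k\to J$.

Enumerate the nonzero homomorphisms $J^k\to J$. If the lemma fails, there are closed subgroups $\Gamma_j\subset(X^u)^k\cap Z$ such that $\Gamma_j$ is killed by none of the first $j$. Passing to a subsequence, we may assume that they converge in the Hausdorff metric to a closed subgroup $\Gamma\subset Z$. The Zariski closure of $\Gamma$ is a proper algebraic subgroup, so some nonzero $\alpha$ kills $\Gamma$. The subgroups $\alpha(\Gamma_j)$ then converge to $\{0\}$. Since $J$ has no small subgroups, $\alpha(\Gamma_j)=0$ for all large $j$, a contradiction. ∎

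*Proof of Proposition 3.1.* For $\nu\in\{0,\dots,s\}^k$, consider the finite subgroup
$$\Gamma_\nu=\{(\phi^{\nu_1}\chi,\dots,\phi^{\nu_k}\chi):\chi\in X[q]\}\subset(X^u)^k.$$
By Lemmas 3.4 and 3.5, it suffices to find a $\nu$ such that no $\alpha_j$ kills $\Gamma_\nu$.

Fix $j$, and choose a nonzero component $\beta\in\operatorname{End}J$ of $\alpha_j$, say the $i$-th. Suppose $\alpha_j$ kills both $\Gamma_\nu$ and $\Gamma_{\nu'}$, where $\nu$ and $\nu'$ agree outside the $i$-th coordinate. Then $\beta\phi^{\nu_i}=\beta\phi^{\nu_i'}$ on $J[q]$.

Let $\dagger$ denote the adjoint for the Weil pairing, so that $\phi\phi^\dagger=\mu$. Multiplying each side by its adjoint gives
$$(\mu^{\nu_i}-\mu^{\nu_i'})\,\beta\beta^\dagger=0\quad\text{on }J[q].$$
On $\operatorname{End}J$ the adjoint is the Rosati involution, so $\beta\beta^\dagger\ne0$ in $\operatorname{End}J$. It is therefore nonzero on $J[q]$ for all large $q$.

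Choose $s_0\ge s$ so that this holds for every $j$ and every $q>s_0$. If $\mu$ has order greater than $s_0$, then $q>s_0$, and we conclude that $\nu_i=\nu_i'$. So each $\alpha_j$ kills $\Gamma_\nu$ for at most $(s+1)^{k-1}$ values of $\nu$. Since $s(s+1)^{k-1}<(s+1)^k$, some $\nu$ remains. ∎

## 4. A uniform version on the moduli space

Fix $g$ and $d$, put $m=3g-3$, and fix $k$ with
$$(kh+1)^{4h^2}<2^k. \tag{5}$$
The stack $\mathcal M_g$ is a smooth Deligne–Mumford stack of finite type over $\mathbb Z$ [DM]. Choose an affine scheme $M$ of finite type with an étale surjection $M\to\mathcal M_g$ and étale coordinates $t=(t_1,\dots,t_m):M\to\mathbb A^m_{\mathbb Z}$. A finite disjoint union of small charts will do.

For $n\ge1$, let $Q_n$ be the set of primes $q\le n$ not dividing $2g-2$. Let $M_n\to M[1/n!]$ be the finite étale cover parametrizing, for each $q\in Q_n$, a primitive $q$-th root of unity and a symplectic basis of $J[q]$. Here $J$ is the Jacobian of the universal curve $\mathcal C$.

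On $M_n$, the bundle $H^1_{\rm dR}(\mathcal C^{(q)}/M_n)$ splits under the deck group $J[q]$ into eigenbundles $\mathcal H_\chi$. Each carries a Gauss–Manin connection $\nabla$ and a Hodge subbundle $\mathcal F_\chi$.

Over $\mathbb C$, the monodromy of $C^{(q)}\to C$ identifies the characters of $J[q]$ with the group $X[q]$ of §3. The pairs $(\mathcal H_\chi,\mathcal F_\chi)$ become the pairs $(H_\chi,F_\chi(t))$. In particular, they have ranks $2h$ and $h$ for $\chi\ne1$. For a similitude $\phi$ of $J[q]$, the map $\chi\mapsto\chi\circ\phi$ is a similitude of $X[q]$ with the same multiplier.

For a tuple $\underline\chi=(\chi_1,\dots,\chi_k)$ of nontrivial characters of $J[q]$, put $\mathcal P_{\underline\chi}=\bigotimes_i\wedge^h\mathcal H_{\chi_i}$. Let $w$ be a local generator of its line subbundle $\bigotimes_i\det\mathcal F_{\chi_i}$. At a point $x$ of $M_n$, form the Taylor series
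$$w_{\underline\chi,x}(T)=\sum_{I\in\mathbb N^m}(\nabla^Iw)(x)\,\frac{T^I}{I!},\qquad \nabla^I=\prod_j\nabla_{\partial/\partial t_j}^{I_j}. \tag{6}$$
Its coefficients lie in the fibre $\mathcal P_{\underline\chi,x}$. The truncation modulo $(T)^{n+1}$ makes sense in every characteristic not dividing $n!$. Changing $w$ multiplies the series by a unit. Over $\mathbb C$, the series converges and gives the parallel transport to $x$ of the value of $w$ at the nearby point with coordinates $t(x)+T$.

**Definition.** An *$n$-configuration* over an algebraically closed field $\kappa$ consists of:

* a point $x\in M_n(\kappa)$;
* for each $q\in Q_n$, a similitude $\phi_q$ of $J[q]$ whose multiplier has order at least $(q-1)/d$;
* for each $q\in Q_n$ and each $k$-tuple $\underline\chi$ of nontrivial characters lying in one $\phi_q$-orbit, a subspace $\Lambda_{\underline\chi}\subset\mathcal P_{\underline\chi,x}$ of dimension less than $2^k$.

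Its *equations* are the series $\lambda(w_{\underline\chi,x}(T))$, where $\lambda$ runs through the linear forms vanishing on $\Lambda_{\underline\chi}$. The configuration is *rigid* if the ideal that its equations generate in $\kappa[T]/(T)^{n+1}$ contains $(T)^n$.

**Proposition 4.1.** *There are $n$ and $p_0$, depending only on $g$ and $d$, such that every $n$-configuration over $\overline{\mathbb F}_p$ with $p>p_0$ is rigid.*

*Proof.* The $n$-configurations are parametrized by a finite disjoint union of products of Grassmann bundles over $M_n$. This is a scheme of finite type over $\mathbb Z$. Locally, rigidity says that two matrices of regular functions have equal rank. So the non-rigid configurations form a constructible subset $\mathcal B_n$.

It suffices to show that $\mathcal B_n(\mathbb C)$ is empty for some $n$. By Chevalley's theorem, the image of $\mathcal B_n$ in $\operatorname{Spec}\mathbb Z$ is then a finite set of primes.

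Suppose that every $\mathcal B_n(\mathbb C)$ is nonempty. Forgetting data gives maps $\mathcal B_{n+1}(\mathbb C)\to\mathcal B_n(\mathbb C)$. Indeed, an inclusion $(T)^n\subset\mathfrak a+(T)^{n+1}$ implies $(T)^{n+1}\subset\mathfrak a+(T)^{n+2}$.

The inverse limit of these sets is nonempty. To see this, recall that a decreasing sequence of nonempty constructible subsets of a complex variety has nonempty intersection, because $\mathbb C$ is uncountable. Hence
$$\mathcal B_n'=\bigcap_{j\ge n}\operatorname{im}\big(\mathcal B_j(\mathbb C)\to\mathcal B_n(\mathbb C)\big)$$
is nonempty. The same fact, applied in fibres, shows that $\mathcal B'_{n+1}\to\mathcal B'_n$ is surjective.

We thus obtain a point $x\in M(\mathbb C)$ and data $\phi_q,\Lambda_{\underline\chi}$ for all primes $q\nmid2g-2$, such that none of the resulting $n$-configurations is rigid. Let $\mathfrak a_n\subset\mathbb C\{T\}$ be the ideal generated by the untruncated equations of the $n$-th configuration. These ideals increase, so they stabilize at an ideal $\mathfrak a$. It contains no power of $(T)$, since otherwise the configurations would be rigid for large $n$.

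By the analytic Nullstellensatz, the zero germ of $\mathfrak a$ has positive dimension. It therefore contains a nonconstant holomorphic arc $\Delta\to M(\mathbb C)$ through $x$. The curves $C_t$ along this arc are not all isomorphic, so $H^{1,0}(C_t)$ is not constant, by Torelli's theorem.

All the equations vanish on the arc. So for every $q$ and every $k$-tuple of nontrivial characters in one $\phi_q$-orbit, the lines (2) lie in $\Lambda_{\underline\chi}$. This holds for small $t$, and hence for all $t\in\Delta$. But $\dim\Lambda_{\underline\chi}<2^k$, which contradicts Proposition 3.1 once $(q-1)/d>s_0$. ∎

## 5. Proof of Theorem C

Take $n$ and $p_0$ from Proposition 4.1, enlarged so that $p_0\ge2n+3$, and put $Q=Q_n$. Let $p,\mathbb F,C_0,\Sigma$ be as in the theorem, and write $W=W(\overline{\mathbb F})$.

Choose $x\in M_n(\overline{\mathbb F})$ and an identification of $\mathcal C_x$ with $C_0\otimes\overline{\mathbb F}$. Since $M_n\to\mathcal M_g$ is étale, each lift $C\in\Sigma$ determines a point $x_C\in M_n(W)$ reducing to $x$. This point determines $C\otimes W$. It suffices to bound the number of points $x_C$.

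**Step 1. Frobenius.** Fix $q\in Q$, and let
$$E=H^1_{\rm cris}(C_0^{(q)}\otimes\overline{\mathbb F}/W)[1/p]=\bigoplus_\chi E_\chi .$$
Its dimension over $W[1/p]$ is $r_q=2+2q^{2g}h$. The $|\mathbb F|$-power Frobenius endomorphism of $C_0^{(q)}$ induces an invertible *linear* operator $\Phi$ on $E$.

The action of $J[q]$ on $C_0^{(q)}$ is defined over $\mathbb F$. Hence
$$\Phi E_\chi=E_{\chi\circ\phi_q},$$
where $\phi_q$ is Frobenius on $J[q]$. This is a similitude with multiplier $|\mathbb F|\bmod q$. Since $p$ is a primitive root modulo $q$, that multiplier has order at least $(q-1)/d$.

We use two standard properties of the comparison between crystalline and de Rham cohomology ([BO1, §7], [BO2]; see also [LV, §3]).

* It is functorial. Each lift $C$ therefore gives a Hodge subspace $F(C)=\bigoplus_\chi F_\chi(C)$ of $E$.
* For two $W$-points of $M_n$ with the same reduction, the resulting identification of de Rham cohomology is given by the Taylor series of the Gauss–Manin connection.

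Let $C,C'\in\Sigma$. An isogeny between the Jacobians of the generic fibres of $C^{(q)}$ and $C'^{(q)}$ extends to the abelian schemes over $W(\mathbb F)$. Its reduction is defined over $\mathbb F$, so it commutes with Frobenius. Hence there is $z\in\mathrm{GL}(E)$ with
$$z\Phi=\Phi z,\qquad zF(C)=F(C'). \tag{7}$$

**Step 2. Respecting the deck group.** Call $C$ and $C'$ *$q$-equivalent* if some invertible $z$ satisfying (7) preserves every $E_\chi$. We claim that $\Sigma$ has at most $\binom{r_q^2+r_q}{r_q}$ equivalence classes.

Let $\pi_\chi$ be the projector onto $E_\chi$, and put $z^\circ=\sum_\chi\pi_\chi z\pi_\chi$. Conjugation by $\Phi$ permutes the projectors, and each projector preserves every $F(C)$. So if $z$ satisfies (7), then $z^\circ$ commutes with $\Phi$ and maps $F(C)$ into $F(C')$. If $C$ and $C'$ are inequivalent, it follows that $\det z^\circ=0$.

Let $C_1,\dots,C_l\in\Sigma$ be pairwise inequivalent. Choose $z_i$ as in (7) with $z_iF(C_1)=F(C_i)$. The polynomials
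$$P_i(z)=\det\big((zz_i^{-1})^\circ\big)$$
satisfy $P_i(z_i)=1$ and $P_i(z_j)=0$ for $j\ne i$. They are therefore linearly independent. They have degree $r_q$ in $r_q^2$ variables, which proves the claim.

Put
$$b_0=n^m\prod_{q\in Q}\binom{r_q^2+r_q}{r_q}.$$
It remains to show that there are at most $n^m$ points $x_C$ when the members of $\Sigma$ are $q$-equivalent for every $q\in Q$. Assume this, and fix $C_*\in\Sigma$, with point $x_*$.

**Step 3. A configuration.** Let $\underline\chi=(\chi_1,\dots,\chi_k)$, where $\chi_i=\chi\circ\phi_q^{\nu_i}$ and $\chi\ne1$. For $C\in\Sigma$, choose a $q$-equivalence $z$ from $C_*$ to $C$, and let $y$ be its restriction to $E_\chi$. Then
$$F_{\chi_i}(C)=\Phi^{\nu_i}y\,\Phi^{-\nu_i}F_{\chi_i}(C_*)\qquad(1\le i\le k).$$
So the line $\bigotimes_i\det F_{\chi_i}(C)$ is spanned by the value at $y$ of a vector-valued polynomial that is independent of $C$. This polynomial has degree $kh$ in the $4h^2$ entries of $y$. It has fewer than $2^k$ coefficients, by (5). As $C$ varies, these lines therefore span a space of dimension less than $2^k$.

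Intersect this span with the lattice $\mathcal P_{\underline\chi,x_*}$. The result is a direct summand $\Lambda_{\underline\chi}$ of rank less than $2^k$. The reductions of these summands modulo $p$, together with $x$ and the $\phi_q$, form an $n$-configuration over $\overline{\mathbb F}$. It is rigid by Proposition 4.1.

**Step 4. Counting zeros.** Put $T_C=t(x_C)-t(x_*)\in(pW)^m$. This vector determines $x_C$, since $t$ is étale.

Consider the series $\lambda(w_{\underline\chi,x_*}(T))$, where $\lambda$ is a $W$-linear form on $\mathcal P_{\underline\chi,x_*}$ vanishing on $\Lambda_{\underline\chi}$. By (6), the coefficient of $T^I$ lies in $\frac1{I!}W$. These series converge on $(pW)^m$. By the second property in Step 1, they vanish at every $T_C$.

Their truncations modulo $(T)^{n+1}$ reduce modulo $p$ to the equations of our rigid configuration. Taking $W[T]$-linear combinations, we obtain series $G_1,\dots,G_m$ such that:

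* each $G_j$ vanishes at every $T_C$;
* the coefficient of $T^I$ in $G_j$ lies in $\frac1{I!}W$;
* the coefficients of $G_j-T_j^n$ in degrees at most $n$ lie in $pW$.

Let $W'=W[\varpi]$ with $\varpi^{n+1}=p$, and put $\widetilde G_j(u)=\varpi^{-n}G_j(\varpi u)$. Normalize the valuation by $v(p)=1$. The coefficient of $u^I$ in $\widetilde G_j-u_j^n$ has valuation at least
$$\begin{cases}1-\dfrac n{n+1}&\text{if }|I|\le n,\\[2mm] \dfrac1{n+1}&\text{if }n<|I|<p,\\[2mm] \dfrac{|I|-n}{n+1}-\dfrac{|I|}{p-1}&\text{if }|I|\ge p.\end{cases}$$
The last quantity is positive, because $|I|-n\ge|I|/2$ and $p-1>2n+2$. Therefore $\widetilde G_j\in W'[[u]]$ and $\widetilde G_j\equiv u_j^n\pmod\varpi$.

The ring $W'[[u]]/(\widetilde G_1,\dots,\widetilde G_m)$ is $\varpi$-adically complete, and its reduction modulo $\varpi$ has dimension $n^m$ over $\overline{\mathbb F}$. So it is generated by $n^m$ elements as a $W'$-module, and it has at most $n^m$ $W'$-algebra homomorphisms to $W'$. Evaluation at the distinct points $T_C/\varpi\in(\varpi W')^m$ gives distinct such homomorphisms. Hence there are at most $n^m$ points $x_C$. ∎

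## 6. Proof of Theorem A

Take $Q,p_0,b_0$ from Theorem C. Fix a residue class modulo $\prod_{q\in Q}q$ that is a primitive root modulo each $q\in Q$. By the prime number theorem for this fixed progression, the product of its primes in $(p_0,c\log N]$ exceeds $N$ for a suitable $c$. So the class contains a prime $p\nmid N$ with $p_0<p\le c\log N$.

Choose a place $v\mid p$ of $K$. Then $v\notin S$, and $v$ is unramified over $\mathbb Q$. The ring of integers of $K_v$ is $W(\mathbb F)$, with $[\mathbb F:\mathbb F_p]\le d$.

Each $C\in\mathrm{Sh}_g(K,S)$ has a smooth proper model over $\mathcal O_{K,S}$. Attach to $C$ two pieces of data:

1. the $\mathbb F$-isomorphism class of its reduction at $v$;
2. the $K$-isogeny classes of $\operatorname{Jac}(C^{(q)})$ for $q\in Q$.

The first takes at most $|\mathbb F|^c\le(\log N)^{c'}$ values, because every curve of genus $g$ over $\mathbb F$ gives an $\mathbb F$-point of the Hilbert scheme of tricanonical curves.

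The abelian variety $\operatorname{Jac}(C^{(q)})$ has dimension $1+q^{2g}h$, and it has good reduction outside $S$ and the places above $q$. Adding those places multiplies $N$ by at most $q^d$. By Theorem B, the second piece of data takes at most $N^{c\log N}$ values. Under $\mathrm{QRH}(\delta)$ it takes at most $N^{c\log\log N}$ values.

By Theorem C, the curves with given data lie in at most $b_0$ isomorphism classes over $\overline K$. Here we use that curves over $\overline K$ which become isomorphic over an extension field are already isomorphic.

It remains to count twists. Fix $C\in\mathrm{Sh}_g(K,S)$, and let $\Gamma=\operatorname{Aut}(C_{\overline K})$, a group of order at most $84(g-1)$. Suppose that $C'\in\mathrm{Sh}_g(K,S)$ is geometrically isomorphic to $C$. The scheme of isomorphisms between their models is finite and unramified over $\mathcal O_{K,S}$ [DM, Theorem 1.11]. So Galois acts on its $\overline K$-points through $G_S$, and the same holds for the action on $\Gamma$.

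Thus $C'$ is determined by a cocycle $G_S\to\Gamma$, and hence by a homomorphism $G_S\to\Gamma\rtimes\operatorname{Aut}(\Gamma)$. Lemma 2.1 leaves at most $N^c$ possibilities. Multiplying these bounds proves both inequalities.

**Effectivity.** The constants in §2, and the constant in the prime number theorem for a fixed modulus, are effective. The remaining constants are computable from the integers $n$ and $p_0$ of Proposition 4.1, which can be found as follows.

A chart $M$ with its universal curve is obtained by slicing the Hilbert scheme of tricanonical curves, which has explicit equations over $\mathbb Z$. For a given $n$, the covers $M_n$ and $\mathcal C^{(q)}$, and the Čech–de Rham descriptions of $\mathcal H_\chi$, $\mathcal F_\chi$ and $\nabla$, are obtained by finite computations with finitely presented algebras and modules (compare [Ur, §3]). So $\mathcal B_n$ is given by explicit equations and inequations, and elimination computes its image in $\operatorname{Spec}\mathbb Z$.

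Do this for $n=1,2,\dots$ until the image is finite. By Proposition 4.1 the procedure stops, and it returns $n$ and $p_0$. It involves only $g$ and $d$. ∎

## References

[Al] L. Alpöge, *Un peu d'effectivité pour les variétés modulaires de Hilbert–Blumenthal*, arXiv:2111.12466.

[AL] L. Alpöge and B. Lawrence, *Conditional algorithmic Mordell*, arXiv:2408.11653.

[BO1] P. Berthelot and A. Ogus, *Notes on Crystalline Cohomology*, Princeton University Press, 1978.

[BO2] P. Berthelot and A. Ogus, *F-isocrystals and de Rham cohomology I*, Invent. Math. 72 (1983).

[CT] Cureton and Thorner, *A quasi-Riemann hypothesis for Dedekind zeta functions*, preprint, hexagon:2610.00200v2 (2026).

[De] P. Deligne, *Représentations ℓ-adiques*, Astérisque 127 (1985).

[dJR] R. de Jong and G. Rémond, *Conjecture de Shafarevitch effective pour les revêtements cycliques*, Algebra Number Theory 5 (2011).

[DM] P. Deligne and D. Mumford, *The irreducibility of the space of curves of given genus*, Publ. Math. IHÉS 36 (1969).

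[Fa] G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. 73 (1983).

[FSW] C. Frei, E. Sofos and M. Widmer, *Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields*, arXiv:2610.18491.

[He] G. Heier, *Uniformly effective Shafarevich conjecture on families of hyperbolic curves over a curve with prescribed degeneracy locus*, J. Math. Pures Appl. 83 (2004).

[LMO] J. Lagarias, H. Montgomery and A. Odlyzko, *A bound for the least prime ideal in the Chebotarev density theorem*, Invent. Math. 54 (1979).

[LS] B. Lawrence and W. Sawin, *The Shafarevich conjecture for hypersurfaces in abelian varieties*, arXiv:2004.09046.

[LV] B. Lawrence and A. Venkatesh, *Diophantine problems and p-adic period mappings*, Invent. Math. 221 (2020).

[MW] J. Mayle and T. Wang, *An effective open image theorem for products of principally polarized abelian varieties*, arXiv preprint, December 2022.

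[Pr] *Recovering curves from isogeny classes of Prym varieties*, arXiv:2609.32065.

[Sc] W. M. Schmidt, *Number fields of given degree and bounded discriminant*, Astérisque 228 (1995).

[SV] A. Sutherland and J. F. Voloch, *Maps between curves and arithmetic obstructions*, arXiv:1709.05734.

[Ur] D. Urbanik, *Effective methods for Diophantine finiteness*, arXiv:2110.14829.

[vK1] R. von Känel, *An effective proof of the hyperelliptic Shafarevich conjecture*, J. Théor. Nombres Bordeaux 26 (2014).

[vK2] R. von Känel, *Modularity and integral points on moduli schemes*, arXiv:1310.7263.
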